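\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\EE}{\mathbf E}
\newcommand{\tX}{\tilde X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\title{The invariance principle for the random Lorentz gas\\ up to stretched exponential times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
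We prove the invariance principle for the three-dimensional Poisson Lorentz gas with scatterers of radius $r$, in the Boltzmann--Grad scaling, on every timescale $T(r)\to\infty$ with $T(r)\le\exp(r^{-\kappa})$. Here $\kappa>0$ is an absolute constant. The previous range, due to Matthies and Winter, was $T(r)=o(r^{-2}|\log r|^{-1})$. The convergence holds in the annealed sense and also conditionally on the scatterers, in probability. The proof does not classify recollisions. It uses the convexity of the scatterers to compare the billiard with a random walk in a random environment.
\end{abstract}

\section{Introduction}

The Lorentz gas is a basic test case for the derivation of diffusion from deterministic mechanics. For randomly placed scatterers, the known results stop before the particle has had time to make complicated returns to its past. In this paper we show that the motion remains diffusive long after that.

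Let $\omega$ be a Poisson process in $\R^3$ of intensity $\rho=1/(\pi r^2)$, conditioned to have no point within distance $r$ of the origin. A fixed ball of radius $r$ is centred at each point of $\omega$, and the balls may overlap. A tracer particle $X(t)$ starts at the origin with a uniformly distributed unit velocity and is reflected elastically. With this normalisation the mean free path is one. As $r\to0$, the process $X$ converges on bounded time intervals to the Markovian flight process $Y$, whose velocity is resampled uniformly at rate one. This goes back to Gallavotti \cite{Gal}, Spohn \cite{Spo} and Boldrighini, Bunimovich and Sinai \cite{BBS}.

The question is for which $T=T(r)\to\infty$ the rescaled path
\begin{equation}\label{eq:scaling}
t\mapsto T^{-1/2}X(Tt)
\end{equation}
converges to a Wiener process. Lutsko and T\'oth \cite{LT} proved convergence for $T=o(r^{-2}|\log r|^{-2})$, by coupling $X$ with $Y$ through a process that remembers one scatterer. Matthies and Winter \cite{MW} sharpened the two-scatterer estimates and reached $T=o(r^{-2}|\log r|^{-1})$. They also showed that this coupling cannot go further. Both papers point out that recollision patterns of arbitrary length appear at $T\sim r^{-2}$ and call for a different method.

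We prove convergence of \eqref{eq:scaling} for all
\[
T(r)\to\infty\quad\text{with}\quad T(r)\le \exp(r^{-\kappa}),
\]
and in particular for every power of $1/r$, see Theorem~\ref{thm:main}. The result holds conditionally on $\omega$, in probability, and includes the asymptotics of the mean square displacement.

The argument has four steps. First, we add a very small noise to each reflection. By convexity, a noisy path is shadowed by a true trajectory of almost the same weight, so the noise does not affect the limit. Second, the noisy process can forget its state completely during a run of about $r^{-\kappa}$ well-behaved collisions, \emph{in a fixed configuration of scatterers}. Third, such runs occur often, because the particle cannot travel far while only meeting scatterers that lie between those it already knows. Fourth, the places at which memory is lost form a doubly stochastic random walk on $\Z^3$, whose corrector is small. Recollisions of any complexity are absorbed into the transition probabilities of this walk.

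We do not remove the upper bound on $T$ altogether. The invariance principle at fixed $r>0$ remains open, see Remark~\ref{rem:limit}.

\paragraph{Related work:}
T\'oth \cite{Toth} proved the invariance principle conditionally on $\omega$ for $T=o(r^{-1})$, both in probability and almost surely along subsequences. The result closest in spirit to ours is by Elboim, Gloria and Hern\'andez \cite{EGH}. Building on Elboim and Sly \cite{ES}, they prove diffusivity of the lattice mirror model of small density $p$ in dimensions $d\ge4$ up to time $\exp(\log^2(1/p))$. They suggest the Lorentz gas as a further application of their induction on scales. Our proof uses no such induction and relies on hyperbolicity, which the mirror model lacks. For planar periodic scatterers with finite horizon, diffusion at fixed radius is due to Bunimovich and Sinai \cite{BS}.

Several of our tools are borrowed. The dispersing effect of convex scatterers is Sinai's \cite{Sin}. The description of orbits as shortest paths is classical, see \cite{BFK}, and \eqref{eq:J} is a form of Hill's formula \cite{BT}. Shadowing is a standard approach to small random perturbations of hyperbolic systems \cite{Kif}. We explore the environment along the path as in \cite{LT}, and use Nummelin's splitting \cite{Num}. The corrector estimate follows the variance method of Gloria and Otto \cite{GO}. The final martingale approximation is that of Maxwell and Woodroofe \cite{MaW} and Peligrad and Utev \cite{PU}.

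\paragraph{Plan of paper:}
Section~\ref{sec:geom} introduces the noisy process. The geometric estimates are in Subsection~\ref{ssec:geom}, the comparison with $X$ in Subsection~\ref{ssec:comp}, and the loss of memory in Subsection~\ref{ssec:memory}. Section~\ref{sec:prob} shows that the scattering events needed for the loss of memory are frequent. The main theorem is stated and proved in Section~\ref{sec:IP}.

\section{Motion of the tracer particle along a sequence of scatterers}\label{sec:geom}

Throughout the paper $r$ is small and
\[
n=\lceil r^{-\kappa}\rceil,\qquad s=r^{n/2},\qquad \eta=r^{1/10},\qquad \delta=r^{9/10}.
\]
The positive constants $c,C$ depend on neither $r$ nor $\kappa$. Finitely many expressions of the form $n^Cr^c$ will occur, and we fix $\kappa$ so small that all of them tend to zero. A probability is \emph{negligible} if it is $O(e^{-Kn})$ for every $K$. Examples are $e^{-cn^2}$, $(n^Cr^c)^n$ and $\exp(-n^{-C}r^{-c})$. Negligible bounds may be summed over $e^{Cn}$ events.

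It is convenient to translate the whole system, so that the initial position is uniform on $[0,1)^3$. We write $\PP$ for the resulting law. Under $\PP$ the law of $\omega$ has density at most $2$ with respect to the unconditioned Poisson law.

A \emph{state} is a pair $z=(x,u)$, where $x$ lies on the boundary of the union of the scatterers and $u$ is a tangent vector at $x$ with $|u|<1$. It describes a particle arriving at $x$ with tangential velocity $u$. We equip the states with the measure $\mu=dx\,du$.

\begin{definition}[Noisy reflection]\label{def:noise}
At each collision draw an independent vector $\xi$, uniform on the ball $B(0,s)\subset\R^3$, and let $\Pi\xi$ be its tangential part. A particle arriving with tangential velocity $u^-$ leaves with unit speed and tangential velocity $u^+=u^-+\Pi\xi$, provided this vector has norm less than one. Otherwise $u^+=u^-$. The resulting process is denoted by $\tX$.
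\end{definition}

The density of $\Pi\xi$ is at most $Cs^{-2}$, and at least $cs^{-2}$ on the disc of radius $s/2$. The kernel $u^-\mapsto u^+$ is symmetric with respect to $du$ and commutes with $u\mapsto-u$. Hence $\tX$, like $X$, preserves $\mu$ and the Liouville measure and is invariant under time reversal. We use two standard consequences.

First, the environment seen from the particle, its velocity and its position modulo $\Z^3$ form a stationary process under $\PP$, in which collisions occur at rate one.

Second, let $\QQ$ be the Palm law of this process at a typical collision $x$. It is invariant under the shift to the next collision. Under $\QQ$, the other centres are Poisson outside $B(x,r)$, the vectors $u^\pm$ are uniform on the unit disc, and flight lengths are $\operatorname{Exp}(1)$ distributed. The law of the first collision under $\PP$ is $\QQ$ biased by the length of the preceding flight. By Cauchy--Schwarz,
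\begin{equation}\label{eq:palm}
\PP(E)\le 2\,\QQ(E)^{1/2}
\end{equation}
for translation invariant events $E$ that concern $\omega$ and the motion from the first collision on.

\subsection{Geometric estimates}\label{ssec:geom}

A \emph{word} is a sequence of centres $y_1,\dots,y_N$, with repetitions allowed. For points $x_0,\dots,x_N$ put
\[
\ell_j=|x_{j+1}-x_j|,\quad v_j=\frac{x_{j+1}-x_j}{\ell_j},\quad \nu_j=\frac{x_j-y_j}{r},\quad
\gamma_j^-=-v_{j-1}\cdot\nu_j,\quad \gamma_j^+=v_j\cdot\nu_j .
\]
These points form an \emph{orbit} for the word and the noise $\xi=(\xi_j)$ if $x_j\in\partial B(y_j,r)$ for $j\ge1$ and
\begin{equation}\label{eq:refl}
v_j-v_{j-1}-\xi_j=\lambda_j\nu_j\quad\text{with }\lambda_j>0,\qquad 0<j<N .
\end{equation}
Then $\lambda_j=\gamma_j^-+\gamma_j^++O(s)$. An orbit is a path of $\tX$ if the cosines $\gamma_j^\pm$ are positive and its flights meet no further scatterer. Define
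\[
\cL_\xi(x)=\sum_{j=0}^{N-1}\ell_j+\sum_{j=1}^{N-1}\xi_j\cdot x_j .
\]

\begin{lemma}\label{lem:convex}
Let $x$ be an orbit with positive cosines.
\begin{enumerate}
\item If $x'$ has the same end points and $|x_j'-y_j|\le r$ for $0<j<N$, then
\begin{equation}\label{eq:convex}
\cL_\xi(x')\ge\cL_\xi(x)+\frac1{2r}\sum_{j=1}^{N-1}\lambda_j|x'_j-x_j|^2 .
\end{equation}
In particular, the word, the noise and the end points determine the orbit.
\item For fixed $x_0$ and $\xi$, solid angle and surface area are related by $dv_0=\cJ\,dx_N$, where
\begin{equation}\label{eq:J}
\cJ=\frac{\gamma_N^-\prod_{j=1}^{N-1}\gamma_j^-\gamma_j^+}{\det H\;\prod_{j=0}^{N-1}\ell_j^2},\qquad
H[h]=\sum_{j=0}^{N-1}\frac{|v_j\times(h_{j+1}-h_j)|^2}{\ell_j}+\sum_{j=1}^{N-1}\frac{\lambda_j}{r}|h_j|^2 .
\end{equation}
The quadratic form $H$ acts on vectors $h_j\perp\nu_j$, with $h_0=h_N=0$.
\end{enumerate}
\end{lemma}

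\begin{proof}
The function $\cL_\xi$ is convex, and its gradient in $x_j$ is $-\lambda_j\nu_j$. The condition $|x'_j-y_j|\le r$ is equivalent to $-\nu_j\cdot(x_j'-x_j)\ge|x'_j-x_j|^2/(2r)$. This gives \eqref{eq:convex}.

Let $g_j$ be the tangential part of $v_{j-1}-v_j+\xi_j$, written in a local orthonormal frame. The map $(x_1,\dots,x_N)\mapsto(v_0,g_1,\dots,g_{N-1})$ has a block triangular derivative. Its diagonal blocks have determinants of modulus $\gamma_1^-/\ell_0^2$ and $\gamma_j^+\gamma_{j+1}^-/\ell_j^2$, $0<j<N$. At $g=0$, the map $(x_1,\dots,x_N)\mapsto(g_1,\dots,g_{N-1},x_N)$ has Jacobian $\det H$, because $H$ is the Hessian of $\cL_\xi$ on the product of the spheres. The quotient of the two Jacobians is $\cJ$.
\end{proof}

We call a word $y_0,\dots,y_N$ with $N\le3n$ \emph{bent} if $\ell_j\ge\eta/2$ and $|v_j-v_{j-1}|\ge\eta$ for all $j$ and every choice of points $x_j\in\bar B(y_j,r)$.

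\begin{lemma}\label{lem:bent}
For a bent word, any noise and any end points $x_0\in\partial B(y_0,r)$, $x_N\in\partial B(y_N,r)$, there is an orbit. It satisfies $\gamma_j^\pm\ge\eta/4$ for $0<j<N$. If $\gamma_N^->0$, then
\begin{equation}\label{eq:Jbent}
\cJ=(1+o(1))\,\gamma_N^-\Bigl(\frac{r^2}4\Bigr)^{N-1}\prod_{j=0}^{N-1}|y_{j+1}-y_j|^{-2}.
\end{equation}
Two orbits with the same word, noise and $x_0$ satisfy
\begin{equation}\label{eq:decay}
|x_j-x_j'|\le 2r\cdot r^{3(N-j)/4}.
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{eq:refl} is the fixed point equation
\[
x_j=y_j+r\,\frac{v_j-v_{j-1}-\xi_j}{|v_j-v_{j-1}-\xi_j|}
\]
on the product of the closed balls. The right side is Lipschitz in $(x_{j-1},x_j,x_{j+1})$, for the maximum norm, with constant $Cr\eta^{-2}\le r^{3/4}$. This gives existence. It also gives $\max_{k\le j}|x_k-x'_k|\le r^{3/4}\max_{k\le j+1}|x_k-x_k'|$ for $j<N$, and hence \eqref{eq:decay}.

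We have $\lambda_j\ge\eta-s$. Taking the scalar product of \eqref{eq:refl} with $v_j+v_{j-1}$ yields $\gamma_j^\pm=\lambda_j/2+O(s/\eta)$. The first sum in $H$ is a nonnegative form of norm at most $C/\eta$, so
\[
\det H=\bigl(1+O(nr\eta^{-2})\bigr)\prod_{j=1}^{N-1}(\lambda_j/r)^2 .
\]
Since $\ell_j=|y_{j+1}-y_j|(1+O(r/\eta))$, formula \eqref{eq:Jbent} follows from \eqref{eq:J}.
\end{proof}

\subsection{Comparison with the Lorentz gas}\label{ssec:comp}

The next result puts no restriction on recollisions.

\begin{proposition}\label{prop:couple}
The processes $X$ and $\tX$ can be coupled, with the same $\omega$ and the same initial position, so that
\[
\PP\Bigl(\sup_{t\le e^n}|X(t)-\tX(t)|>1\Bigr)\le Ce^{-3n}.
\]
\end{proposition}

\begin{proof}
Put $N=\lceil e^{4n}\rceil$ and $\eps=s^{1/10}$, so that $N\le1/\eps$ and $\eps\le r$. Let $x_0=\tX(0)$ and let $x_1,\dots,x_N$ be the first collision points of $\tX$. Call this path \emph{regular} if all $\ell_j$ and $\gamma_j^\pm$ are at least $\eps$, and each flight keeps distance at least $r+\eps$ from all centres except those of the scatterers at its ends. One flight violates these conditions with $\QQ$-probability at most $C\eps/r$. The same bound holds for the initial flight under $\PP$. By \eqref{eq:palm}, the path is regular outside an event of negligible probability.

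Let $x$ be regular. It is then an orbit with $\lambda_j\ge\eps$. Let $x^*$ minimise $\cL_0$ over the product of the closed balls $\bar B(y_j,r)$, with the same end points as $x$. By \eqref{eq:convex},
\[
\frac{\eps}{2r}\sum_j|x_j^*-x_j|^2\le\cL_\xi(x^*)-\cL_\xi(x)\le\sum_j\xi_j\cdot(x_j^*-x_j).
\]
Hence $|x_j^*-x_j|\le 2r\sqrt N s/\eps\le rs\eps^{-2}$ and $|v_j^*-v_j|\le Cs\eps^{-3}$. In particular $v^*_j\ne v_{j-1}^*$. Minimality therefore forces $x_j^*$ to lie on its sphere and to satisfy \eqref{eq:refl} with $\xi=0$. The cosines stay positive and the flights still miss all other scatterers. Thus $x^*$ is a trajectory of $X$.

To compare the Jacobians, extend $H$ and $H^*$ to $\R^{3(N-1)}$ by the identity on the normal directions. The extensions are block tridiagonal and bounded below by $\eps/2$, and their entries differ by at most $Cs\eps^{-4}$. So $|\log\det H-\log\det H^*|\le CNs\eps^{-5}\le C\eps^4$. The other factors in \eqref{eq:J} obey the same bound, which gives $\cJ^*/\cJ=1+O(\eps^4)$.

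Now fix $\omega$, $x_0$ and $\xi$. The map $v_0\mapsto v_0^*$ on the regular initial velocities is injective, since $v_0^*$ determines the word and $x_N$, and these determine $x$. Its Jacobian is $1+O(\eps^4)$. We can therefore couple the two uniform initial velocities so that they are related by this map outside an event of negligible probability. Corresponding collision times then differ by at most $Cs\eps^{-3}$, and the paths stay within distance one until the $N$-th collision. By Markov's inequality, this collision occurs before time $e^n+1$ with probability at most $Ce^{-3n}$.
\end{proof}

\subsection{Loss of memory}\label{ssec:memory}

A centre is \emph{isolated} if there is no other centre within distance $\delta$. Two centres $y,y'$ are \emph{linked} if there is no third centre within distance $3r$ of the segment $[y,y']$. For $i\in\Z^3$ let $Q_i=i+[0,1)^3$.

\begin{definition}[Admissible paths]\label{def:adm}
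A path of $\tX$ with consecutive collisions $x_0,\dots,x_n$ on scatterers centred at $y_0,\dots,y_n$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item At $x_0$ we have $|u^+-u^-|\le s/4$.
\item For $0\le j<n$ we have $\eta\le\ell_j\le n$ and $\gamma_j^\pm\ge\eta$. The flight $[x_j,x_{j+1}]$ keeps distance at least $(1+\eta)r$ from all centres other than $y_j,y_{j+1}$.
\item The centre $y_n$ is isolated and linked to $y_{n-1}$, and $v_{n-1}\cdot e_1\le0$.
\end{enumerate}
For fixed $\omega$, let $\alpha_i(z)$ be the probability that the path from the state $z$ is admissible with $y_n\in Q_i$. Put $m_i=\int\alpha_i\,d\mu$.
\end{definition}

\begin{definition}[Good cubes]\label{def:good}
Let $c_1>0$ be the absolute constant provided by Lemma~\ref{lem:good}. The cube $Q_i$ is \emph{good} if $c_1\le m_i\le1/c_1$ and the following holds. For any isolated centres $y\in Q_i$ and $y'\in Q_j$ with $|i-j|\le1$, possibly equal, at least $c_1r^{-2}$ centres in $Q_{i+10e_1}$ are linked to both $y$ and $y'$.

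We put $f_i=\alpha_i/m_i$ if $Q_i$ is good, and $f_i=0$ otherwise.
\end{definition}

A \emph{block} is a piece of the path of $\tX$ with $2n+3$ consecutive collisions. Its initial state $z$ is the state at the first of them. Its \emph{terminal state} is $z'=(x,-u^+)$, taken at the last one. Time reversal exchanges $z$ and $z'$. A block is \emph{short} if its duration lies in $[1,3n^2]$.

Let $P(z,dz')$ be the probability that the block from $z$ is short and has its terminal state in $dz'$. The measure $\mu(dz)P(z,dz')$ is symmetric. Let $p(i,j)=1/7$ for $|i-j|\le1$, and $p(i,j)=0$ otherwise.

\begin{lemma}\label{lem:doeblin}
There is an absolute constant $c_*>0$ such that, for almost every $\omega$,
\begin{equation}\label{eq:doeblin}
P(z,dz')\ge c_*\sum_{i,j}p(i,j)f_i(z)f_j(z')\,\mu(dz').
\end{equation}
\end{lemma}

\begin{proof}
For $z=(x,u)$ put $\gamma(z)=(1-|u|^2)^{1/2}$. Given $\xi=(\xi_1,\dots,\xi_{n-1})$, let $\mathcal W_i(z,\xi)$ be the set of words of admissible paths from $z$ with this noise and with $y_n\in Q_i$. These words are bent. Define
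\[
\Gamma_i(z)=\frac{r^2\gamma(z)}{s^2}\;\EE_\xi\sum_{w\in\mathcal W_i(z,\xi)}\Bigl(\frac{r^2}{4}\Bigr)^{n-1}\prod_{k=0}^{n-1}|y_{k+1}-y_k|^{-2}.
\]
At $x_0$ the vector $u^+$ has density at most $Cs^{-2}$, and $du^+=\gamma_0^+dv_0$ with $\gamma_0^+=(1+o(1))\gamma(z)$. Integrating \eqref{eq:Jbent} over $x_n\in\partial B(y_n,r)$ gives
\[
\alpha_i(z)\le C\,\Gamma_i(z).
\]

Let $Q_i,Q_j$ be good with $|i-j|\le1$. Take $w\in\mathcal W_i(z,\xi)$ and $w'\in\mathcal W_j(z',\xi')$, and a centre $y^*\in Q_{i+10e_1}$ linked to both $y_n$ and $y_n'$. Consider the word
\[
y_0,\dots,y_n,\ y^*,\ y_n',\dots,y_0'.
\]
It is bent, because the $e_1$-component of the direction of motion changes by at least $1/3$ at each of $y_n,y^*,y'_n$. As noise we use $\xi$, then three arbitrary vectors, then $\xi'$ in reverse order. Note that \eqref{eq:refl} is invariant under time reversal with the same noise vectors. Lemma~\ref{lem:bent} provides an orbit joining the positions of $z$ and $z'$.

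Compare its first $n$ flights with the admissible path that has word $w$. By \eqref{eq:decay}, the points $x_0,\dots,x_{n-1}$ move by at most $2r^{7/4}=o(\eta r)$, and $v_0$ changes by $o(s)$. The same holds at the other end. The four middle flights join linked centres. Hence no flight is obstructed, and the orbit is a short block. The changes of tangential velocity that it requires at its first and last collisions are at most $s/2$.

By \eqref{eq:Jbent} with $N=2n+2$, and since $|y^*-y_n|,|y^*-y_n'|\le C$, this word contributes at least
\[
c\,s^{-4}\gamma(z)\gamma(z')\Bigl(\frac{r^2}{4}\Bigr)^{2n+1}\prod_{k=0}^{n-1}|y_{k+1}-y_k|^{-2}|y'_{k+1}-y'_k|^{-2}
\]
to the density of the terminal state at $z'$, given the interior noise. Sum over $w$, $w'$ and the at least $c_1r^{-2}$ choices of $y^*$, and average over the noise. The result is at least
\[
c\,\Gamma_i(z)\Gamma_j(z')\ge c\,\alpha_i(z)\alpha_j(z')\ge c\,c_1^2f_i(z)f_j(z').
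\]
Different pairs $(i,j)$ use different words, so their contributions add.
\end{proof}

\section{Probability of scattering events}\label{sec:prob}

We now show that almost all cubes are good, and that a particle which travels far makes many admissible paths. We use two standard properties of Poisson processes, see \cite{LP}. One is the Mecke formula. The other is that the process remains Poisson outside a region found by an adapted exploration.

\subsection{Unexplored regions}

The \emph{free process} from $(x_0,v_0)$ has independent $\operatorname{Exp}(1)$ flight lengths. At $x_j$ it draws a normal $\nu_j$ with density $\pi^{-1}(v_{j-1}\cdot\nu)_-$, puts $y_j=x_j-r\nu_j$, and is reflected as in Definition~\ref{def:noise}. It ignores the earlier centres.

In three dimensions the specular reflection $\bar v_j$ of $v_{j-1}$ is uniform on the sphere. Hence the variables $\ell_j,\bar v_j,\xi_j$ are all independent. Moreover $|v_j-\bar v_j|\le2\sqrt s$, and the velocities $\bar v_j$ define a copy of $Y$.

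A path with $N$ flights is \emph{separated} if each $y_k$ has distance at least $2\delta$ from all flights not incident to $x_k$ and, for $k\ge2$, from the whole line $x_0+\R v_0$.

\begin{lemma}\label{lem:free}
\begin{enumerate}
\item For $N\le1/r$, the free process is separated with probability at least $1-CN^2r^{1/2}$.
\item Suppose that $\omega$ is known on a set $\cO\supset B(x_0,r)$ and is Poisson outside $\cO$. Consider the separated paths that avoid the known scatterers and have all $y_k\notin\cO$. On this set, the law of the first $N$ flights of $\tX$ dominates that of the free process. Given such a path, the other centres are Poisson outside $\cO$ and the $r$-neighbourhood of the path.
\end{enumerate}
Both statements also hold without noise. For $\cO=B(x_0,r)$ they also hold for two particles with independent uniform initial velocities, if separation is required between the two paths as well.
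\end{lemma}

\begin{proof}
For part 1 we may replace $v_j$ by $\bar v_j$ and $y_k$ by $x_k$, if we replace $2\delta$ by $4\delta$. A step $\ell\bar v$ has density $e^{-|x|}/(4\pi|x|^2)$. It therefore falls within distance $a$ of any given line with probability at most $Ca$. This handles a vertex that comes after the flight in question, or that belongs to the other path. For a vertex $x_k$ and a later flight from $x_j$, we have $|x_j-x_k|\le r^{3/5}$ with probability at most $Cr^{3/5}$. Otherwise the flight passes within $4\delta$ of $x_k$ with probability at most $C(\delta r^{-3/5})^2=Cr^{3/5}$. Sum over all pairs.

Part 2 is Gallavotti's change of variables. In the Mecke formula, each new centre has intensity
\[
\rho r^2(v\cdot\nu)_-\,d\nu\,d\ell=\pi^{-1}(v\cdot\nu)_-\,d\nu\,d\ell .
\]
The path occurs if its $r$-neighbourhood contains no other centre. Outside $B(x_0,r)$ this neighbourhood has volume at most $\pi r^2\sum\ell_j$. So it is empty with probability at least $e^{-\sum\ell_j}$.
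\end{proof}

\begin{lemma}\label{lem:fresh}
\begin{enumerate}
\item Under $\PP$, the path of $\tX$ from its first collision is admissible with probability at least $c$.
\item In the setting of Lemma~\ref{lem:free}(2), suppose that the ray from $x_0$ in direction $v_0$ meets no known scatterer. Suppose also that there is a unit vector $e$ with $e\cdot v_0\ge0$ such that the half-space $\{x:(x-x_0-v_0)\cdot e\ge-3\delta\}$ is disjoint from $\cO$. Let $1\le k\le2n+3$. Then, with probability at least $cn^{-1/2}$, the path from the $k$-th collision is admissible and the first $k+n$ flights have length at most $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N=k+n$, with $k=1$ in part 1. For the free process, require
\[
|\xi_k|\le s/4,\qquad \ell_{N-1}\le1,\qquad \bar v_{N-1}\cdot e_1\le-\tfrac12 .
\]
This has probability at least $c$. In part 2 require in addition
\[
\ell_0\ge1,\qquad \ell_1\bar v_1\cdot e\ge3,\qquad \sum_{j=2}^{l}\ell_j\bar v_j\cdot e\ge0\quad(2\le l\le N-2).
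\]
By Sparre Andersen's theorem, a random walk with a symmetric continuous step law stays positive for $l$ steps with probability $4^{-l}\binom{2l}{l}$. By independence, all the conditions hold with probability at least $cn^{-1/2}$.

Now discard the paths that are not separated, have a flight length outside $[\eta,n]$, or have a cosine below $\eta$. They have probability at most $C(n^2r^{1/2}+n\eta+ne^{-n})=o(n^{-1/2})$. In part 2 the remaining paths lie, from $x_1$ on, at distance at least $3\delta$ from $\cO$. So Lemma~\ref{lem:free}(2) applies in both parts.

Given such a path, it is admissible from $x_k$ if no further centre lies in three sets. These are the $(1+\eta)r$-neighbourhood of its last $n$ flights, the $3r$-neighbourhood of $[y_{N-1},y_N]$, and $B(y_N,\delta)$. Outside the $r$-neighbourhood of the path, they contain on average at most $C(\eta n^2+1+\delta^3r^{-2})\le C$ centres. They are therefore empty with probability at least $c$.
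\end{proof}

In the next proof we use the bounded differences inequality \cite{BLM}. If $S$ is a function of independent variables, and changing the $k$-th variable changes $S$ by at most $b_k$, then $|S-\EE S|>t$ has probability at most $2\exp(-2t^2/\sum b_k^2)$.

\begin{lemma}\label{lem:good}
If the absolute constant $c_1$ is small enough, the probability that $Q_i$ is not good is negligible.
\end{lemma}

\begin{proof}
We work with the unconditioned Poisson law. By translation invariance,
\[
\EE m_i=4\pi e^{-4r/3}\,\QQ(\text{the path is admissible}).
\]
By Lemma~\ref{lem:fresh}(1) and \eqref{eq:palm}, this lies in $[c,C]$.

The variable $m_i$ depends only on $\omega\cap B(i,2n^2)$. Cover this ball by $Cn^6\delta^{-3}$ disjoint cubes of side $\delta$. Changing $\omega$ in one cube only affects admissible paths that meet the concentric ball of radius $5\delta$. Their flights are longer than the diameter of this ball, so one of them crosses its boundary. The flux through that boundary is at most $C\delta^2$. By invariance of $\mu$, the affected paths have measure at most $Cn\delta^2$. Thus $\sum b_k^2\le Cn^8\delta$, and $m_i\in[c_1,1/c_1]$ up to negligible probability.

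For the second condition we apply the Mecke formula to $y,y'$, which costs a factor $Cr^{-4}$. So fix $y,y'$, either equal or at distance at least $\delta$, and let the other centres be Poisson outside $B(y,\delta)\cup B(y',\delta)$. Let $S$ count the centres in $Q_{i+10e_1}$ linked to both. The positions for which one of $y,y'$ obstructs the link to the other lie in two cones of angle $Cr/\delta$. For every other position, both links are present with probability at least $c$. Hence $\EE S\ge cr^{-2}$.

The centres counted by $S$ have directions at least $r/10$ apart as seen from $y$, since otherwise one would obstruct another. The same holds as seen from $y'$. Partition space into cubes of side $r$. Only cubes at a distance $d\in[\delta/2,20]$ from $\{y,y'\}$ matter. Such a cube affects only directions in cones of angle $Cr/d$, so it changes $S$ by at most $Cd^{-2}$. Therefore
\[
\sum b_k^2\le Cr^{-3}\int_{\delta/2}^{\infty}a^{-2}\,da\le Cr^{-39/10}.
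\]
It follows that $S<\EE S/2$ has probability at most $2\exp(-cr^{-1/10})$.
\end{proof}

\subsection{Escape from the explored region}

To apply Lemma~\ref{lem:fresh}(2), the particle must be on a ray that leaves all known scatterers behind. It could avoid this by always flying towards a known scatterer and meeting new ones on the way. The next lemma shows that it cannot get far in this manner. In this subsection we place the origin at the initial position.

An \emph{$R$-chain} is a finite sequence of distinct centres in which every term has one of the following properties:
\begin{itemize}
\item it lies in $\bar B(0,R+r)$;
\item it lies within distance $2r$ of a segment joining two earlier terms;
\item it lies within distance $2r$ of a segment joining an earlier term to a point of $\bar B(0,R-\sqrt r)$.
\end{itemize}

\begin{lemma}\label{lem:barrier}
Let $1\le R\le n^6$ and $R^*=R+4nr$. The probability that some $R$-chain leaves $\bar B(0,R^*)$ is negligible.
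\end{lemma}

\begin{proof}
Put $\eps=r^{1/7}$ and define the depth $d(x)=R^*-|x|$. Suppose a chain leaves the ball, and let $a_0$ be its first term of negative depth. Then $d(a_0)\ge-2r$. We construct successively earlier terms $a_1,\dots,a_n$ with $d(a_k)\le3kr$.

Let $a_k$ be given, with $k<n$. Since $|a_k|>R+r$, it lies within $2r$ of a point $a=(1-\theta)y+\theta y'$ on one of the permitted segments. We name the ends so that $\theta\le1/2$. Both ends have nonnegative depth. Concavity of $d$ and the identity $(1-\theta)|y|^2+\theta|y'|^2-|a|^2=\theta(1-\theta)|y-y'|^2$ give
\begin{equation}\label{eq:depth}
(1-\theta)d(y)+\theta d(y')\le d(a)\le(3k+2)r,\qquad \theta|y-y'|^2\le Cn^7r .
\end{equation}
An end with weight at least $\eps$ thus has depth at most $3nr/\eps<\sqrt r$, and so it is a term of the chain. We distinguish two types of step.

\emph{Type 1: $\theta\le\eps$.} Put $a_{k+1}=y$. By \eqref{eq:depth}, $d(a_{k+1})\le3(k+1)r$ and $|a_k-a_{k+1}|\le C(\eps n^7r)^{1/2}$.

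\emph{Type 2: $\theta>\eps$.} Let $a_{k+1}$ be the end of smaller depth and $a'_{k+1}$ the other end. Then $d(a_{k+1})\le(3k+2)r$ and $d(a'_{k+1})\le3nr/\eps$. The term $a_k$ lies within $2r$ of $[a_{k+1},a'_{k+1}]$, and this segment has length at most $\ell_*=C(n^7r/\eps)^{1/2}$.

We bound the expected number of such configurations by the Mecke formula. The $a_k$ are distinct, but an auxiliary point $a'_{k+1}$ may coincide with other points. There are at most $(Cn)^n$ patterns of types and coincidences. Fix one. If $a'_{k+1}=a_l$, then $l>k$, since $a'_{k+1}$ precedes $a_k$ in the chain. We may therefore integrate in the following order.
\begin{enumerate}
\item The point $a_n$ contributes at most $\rho\,Cn^{18}\le r^{-3}$.
\item Each distinct auxiliary point that is not among the $a_l$ lies within $Cn\ell_*$ of $a_n$, in a shell of thickness $3nr/\eps$. It contributes at most $C\rho(n\ell_*)^2nr/\eps\le n^C\eps^{-2}$. There is at most one such point per step of type 2.
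\item The points $a_{n-1},\dots,a_0$ lie in a shell of thickness $4nr$. A step of type 1 contributes at most $C\rho(\eps n^7r)nr\le n^C\eps$. A step of type 2 contributes at most $C\rho r^2\ell_*\le n^C(r/\eps)^{1/2}$.
\end{enumerate}
The total is at most
\[
r^{-3}\bigl(n^C(\eps+r^{1/2}\eps^{-5/2})\bigr)^n=r^{-3}(2n^Cr^{1/7})^n,
\]
which is negligible.
\end{proof}

\begin{proposition}\label{prop:freq}
Fix a residue class modulo $2n+3$. Outside an event of negligible probability, the following holds. If $\tX$ leaves $B(0,3n^6)$, then before doing so it starts admissible paths at $n^2$ or more collisions whose index lies in this class.
\end{proposition}

\begin{proof}
For $1\le l\le n^3$ put $R_l=ln^3$. Let $\sigma_l$ be the first time at which $|\tX|\ge R_l$ and the open forward ray of the particle meets neither $\bar B(0,R_l-\sqrt r)$ nor a scatterer hit so far. These times are nondecreasing in $l$. Call $l$ \emph{proper} if $\sigma_l<\infty$ and $|\tX|\le R_l+5nr$ on $[0,\sigma_l]$.

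Suppose $t<\sigma_l$ and $|\tX(t)|\ge R_l$. Then the particle lies on a segment from the last scatterer it hit to a scatterer already hit, or to $\bar B(0,R_l-\sqrt r)$. Hence the centres hit up to time $\sigma_l$, ordered by their first hits, form an $R_l$-chain. By Lemma~\ref{lem:barrier}, up to negligible probability, $|\tX|\le R_l+5nr$ until time $\sigma_l$ for every $l$. On this event, if the particle leaves $B(0,3n^6)$, then every $l$ is proper.

Let $\mathcal A_l$ be generated by the path up to $\sigma_l$, the centres hit by then, and $\omega\cap B(0,R_l-1)$. Given $\mathcal A_l$, the environment is Poisson outside the union $\cO$ of $B(0,R_l-1)$ and the $r$-neighbourhood of the path.

Suppose that $l$ is proper, and let $x_0,v_0$ be the position and velocity at $\sigma_l$. Then $\cO\subset\bar B(0,R_l+6nr)$, and the forward ray meets no known scatterer. Because the ray misses $\bar B(0,R_l-\sqrt r)$, we have $x_0\cdot v_0\ge-C(R_l\sqrt r)^{1/2}=-o(1)$. Consequently
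\[
|x_0+v_0|\ge R_l+\frac1{5R_l},\qquad v_0\cdot(x_0+v_0)>0 .
\]
So Lemma~\ref{lem:fresh}(2) applies with $e=(x_0+v_0)/|x_0+v_0|$. Choose $k$ so that the $k$-th collision after $\sigma_l$ has its index in the given class.

Call $l$ a success if it is not proper, or if the event in that lemma occurs. Given $\mathcal A_l$, this has probability at least $cn^{-1/2}$. The event in the lemma involves only the next $4n^2$ units of time and the centres in $B(0,R_l+5n^2)$. Thus the success of $l$ is $\mathcal A_{l+1}$-measurable, and different proper successes give different admissible paths, all inside $B(0,3n^6)$. The number of successes dominates a binomial variable with parameters $n^3$ and $cn^{-1/2}$. It is less than $n^2$ with probability at most $\exp(-cn^{5/2})$.
\end{proof}

\section{Application to the invariance principle}\label{sec:IP}

Let $W$ be the Wiener process in $\R^3$ with covariance $\frac23tI$. This is the diffusive limit of $Y$, whose velocity autocorrelation is $\frac13e^{-t}I$. We state the theorem for the particle started at the origin.

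\begin{theorem}\label{thm:main}
There is $\kappa>0$ with the following property. Let $T=T(r)$ satisfy $T(r)\to\infty$ as $r\to0$ and $T(r)\le\exp(r^{-\kappa})$. Then, for every bounded continuous function $F$ on $C([0,1],\R^3)$,
\begin{equation}\label{eq:main}
\lim_{r\to0}\EE\,\Bigl|\EE\bigl[F\bigl(T^{-1/2}X(T\,\cdot)\bigr)\bigm|\omega\bigr]-\EE F(W)\Bigr|=0 .
\end{equation}
In particular, $T^{-1/2}X(T\,\cdot)\Rightarrow W$ in the annealed sense. Moreover,
\begin{equation}\label{eq:msd}
\lim_{r\to0}T^{-1}\EE|X(T)|^2=2 .
\end{equation}
\end{theorem}

In the proofs we return to the uniformly translated system. Let $\cF_t$ be generated by $\omega$ and by the position and velocity of $\tX$ up to time $t$. The theorem rests on the following bound.

\begin{proposition}\label{prop:drift}
For $1\le t\le e^{2n}$,
\[
\bigl\|\EE[\tX(t)-\tX(0)\mid\cF_0]\bigr\|_2\le n^Ct^{1/4}.
\]
\end{proposition}

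\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to treat bounded Lipschitz $F$. Put $M=\lceil r^{-1/30}\rceil$ and let $1\le t\le M^3$. Apply Lemma~\ref{lem:free} with $N=\lceil2t\rceil$. It shows that either of $X,\tX$ can be coupled to stay within distance one of $Y$ on $[0,t]$, outside an event of probability
\begin{equation}\label{eq:short}
Ct^2r^{1/2}+Ce^{-ct}.
\end{equation}
Likewise, two particles in the same environment can be coupled to two independent copies of $Y$.

\emph{The case $T\le M^3$.} The couplings and Donsker's theorem show that the first two moments of the conditional expectation in \eqref{eq:main} converge to $\EE F(W)$ and $(\EE F(W))^2$. This proves \eqref{eq:main}. For $t=T$ the probability \eqref{eq:short} is $o(1/T)$. Since the speed is one, \eqref{eq:msd} follows as well.

\emph{The case $T>M^3$.} By Proposition~\ref{prop:couple} it is enough to prove both statements for $\tX-\tX(0)$. Choose a power of two $K$ with $T\le KM<2T$, and define
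\[
\beta_j^k=\EE\bigl[\tX(j2^kM)-\tX((j-1)2^kM)\bigm|\cF_{(j-1)2^kM}\bigr],\qquad
\Delta_k=\Bigl\|\max_{l\le2^{-k}K}\Bigl|\sum_{j\le l}\beta_j^k\Bigr|\Bigr\|_2 .
\]
By stationarity and Proposition~\ref{prop:drift}, $\|\beta^k_j\|_2\le n^C(2^kM)^{1/4}$ for $2^k\le K$. The variables $\beta^k_{2j-1}+\beta^k_{2j}-\beta_j^{k+1}$ are martingale differences in $j$, of norm at most $\|\beta_1^k\|_2$. Apply Doob's inequality to them, and bound the largest unpaired term by the square root of the sum of squares. This gives
\[
\Delta_k\le\Delta_{k+1}+3(2^{-k}K)^{1/2}\|\beta_1^k\|_2 .
\]
For $2^k=K$ we have $\Delta_k=\|\beta_1^k\|_2$. Summing over $k$ yields
\[
\Delta_0\le n^CK^{1/2}M^{1/4}=o(\sqrt T).
\]
Put $\zeta_j=\tX(jM)-\tX((j-1)M)$ and $D_j=\zeta_j-\beta_j^0$. The $D_j$ are stationary martingale differences with $|D_j|\le2M=o(\sqrt T)$, and
\begin{equation}\label{eq:mart}
\Bigl\|\sup_{t\le T}\Bigl|\tX(t)-\tX(0)-\sum_{j\le t/M}D_j\Bigr|\Bigr\|_2=o(\sqrt T).
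\end{equation}

Next we claim that
\begin{equation}\label{eq:qv}
M^{-2}\sum_{j\le M}D_j\otimes D_j\to\tfrac23I\quad\text{in }L^1 .
\end{equation}
With the increments of $Y$ in place of $D_j$, this follows by computing the variance. Indeed, these increments have fourth moments $O(M^2)$, and non-adjacent ones are independent up to an error $e^{-M}$. The convergence passes to the $\zeta_j$, because the sum is bounded by $M$ and \eqref{eq:short} is $o(1/M)$ for $t=M^2$. It passes to the $D_j$, because $\|\beta_j^0\|_2=o(\sqrt M)$.

Since $T/M^2\to\infty$, stationarity and \eqref{eq:qv} give
\[
T^{-1}\sum_{j\le tT/M}D_j\otimes D_j\to\tfrac23tI\quad\text{in }L^1,\qquad t\in[0,1].
\]
With \eqref{eq:mart}, this proves \eqref{eq:msd}.

Martingales whose jumps tend to zero uniformly, and whose quadratic variations converge in probability to $\frac23tI$, converge in law to $W$ \cite[Theorem 7.1.4]{EK}. Every sequence $r\to0$ has a subsequence along which these hypotheses and the approximation \eqref{eq:mart} hold almost surely under the conditional law given $\cF_0$. Hence the conditional law of the rescaled path given $\cF_0$ converges in probability to that of $W$. Averaging over the initial velocity gives \eqref{eq:main}.
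\end{proof}

\begin{remark}\label{rem:limit}
We have not optimised $\kappa$. Some upper bound on $T$ is inherent in the proof. The exceptional probabilities in Section~\ref{sec:prob} are only stretched exponentially small in $1/r$, and Lemma~\ref{lem:barrier} needs $R$ to be at most a small power of $1/r$. We make no claim about $T\to\infty$ at fixed $r$.
\end{remark}

It remains to prove Proposition~\ref{prop:drift}. We begin with a lemma on random walks. Recall the kernel $p$ from Lemma~\ref{lem:doeblin}.

\begin{lemma}\label{lem:corrector}
Let $(\omega_k)_{k\in\Z^3}$ be i.i.d.\ and let $\Lambda\ge2$. Let $q$ be a symmetric stochastic matrix on $\Z^3$ that is a shift covariant function of $(\omega_k)$. Assume that $q(i,j)=0$ for $|i-j|>\Lambda$, and that the row $q(i,\cdot)$ depends only on the $\omega_k$ with $|k-i|\le\Lambda$. Put
\[
A=pq,\qquad b(i)=\sum_jA(i,j)(j-i),\qquad \chi=(t^{-1}+1-A)^{-1}b,\qquad t\ge1 .
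\]
Then $|\chi|\le2\Lambda t$ and $\EE|\chi(0)|^2\le\Lambda^Ct^{1/2}$.
\end{lemma}

\begin{proof}
The first bound follows from $|b|\le2\Lambda$. For the second we treat each coordinate separately, and write $\nabla$ for the nearest neighbour gradient.

The matrix $A$ is doubly stochastic. If $|i-i'|=1$, then both $A(i,k)$ and $A(i',k)$ are at least $q(i,k)/7$. Thus, for any function $g$,
\begin{equation}\label{eq:ell}
|g(i)-g(i')|^2\le14\sum_{j\in\{i,i'\}}\sum_kA(j,k)|g(k)-g(j)|^2 .
\end{equation}
It follows that $\langle g,(1-A)g\rangle\ge c\|\nabla g\|^2$ on $\ell^2(\Z^3)$. The same holds for stationary fields, with the scalar product $\EE[g(0)h(0)]$.

We have $b=p\tilde b$, where $\tilde b(j)=\sum_kq(j,k)(k-j)$. Symmetry and stationarity of $q$ give $\EE b=0$, and hence $\EE\chi=0$. They also give
\[
\EE[b(0)\chi(0)]=\tfrac12\,\EE\sum_kq(0,k)\,k\,\bigl(p\chi(0)-p\chi(k)\bigr)\le\Lambda^C\|\nabla\chi(0)\|_2 .
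\]
Testing the equation for $\chi$ against $\chi$, we obtain $\|\nabla\chi(0)\|_2\le\Lambda^C$.

Nash's inequality on $\Z^3$ states that $\|g\|_{\ell^2}^{10/3}\le C\|\nabla g\|_{\ell^2}^2\|g\|_{\ell^1}^{4/3}$. The function $g_u=e^{-u(1-A)}\mathbf 1_j$ has $\ell^1$ norm one. By \eqref{eq:ell}, $\frac d{du}\|g_u\|^2_{\ell^2}\le-c\|g_u\|_{\ell^2}^{10/3}$, so $\|g_u\|_{\ell^2}\le Cu^{-3/4}$. Integrating against $e^{-u/t}$ yields, for every environment,
\begin{equation}\label{eq:nash}
\|(t^{-1}+1-A)^{-1}\|_{\ell^1\to\ell^2}\le Ct^{1/4}.
\end{equation}

Let $A^k,\chi^k$ be obtained by resampling $\omega_k$. Then $(t^{-1}+1-A^0)(\chi^0-\chi)=h$, where
\[
h(j)=\sum_l(A^0-A)(j,l)\bigl(l-j+\chi(l)-\chi(j)\bigr).
\]
This function vanishes for $|j|>\Lambda+1$, and the gradient bound gives $\EE\|h\|_{\ell^1}^2\le\Lambda^C$. The Efron--Stein inequality \cite{BLM}, stationarity and \eqref{eq:nash} now yield
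\[
\EE|\chi(0)|^2\le\tfrac12\sum_k\EE|\chi^k(0)-\chi(0)|^2=\tfrac12\,\EE\|\chi^0-\chi\|_{\ell^2}^2\le\Lambda^Ct^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:drift}]
Put $L=n^7$.

\emph{Step 1: marked blocks.} Divide the collisions of $\tX$ into consecutive blocks. Using extra randomness, \emph{mark} a short block having states $z,z'$ with the label $(i,j)$, with probability equal to the Radon--Nikodym derivative
\[
\frac{c_*\,p(i,j)f_i(z)f_j(z')\,\mu(dz)\mu(dz')}{\mu(dz)P(z,dz')}.
\]
By \eqref{eq:doeblin} these probabilities sum to at most one. The rule is invariant under time reversal, with $i$ and $j$ exchanged.

If $Q_j$ is good, a block from $z$ receives the label $(i,j)$ with probability $c_*p(i,j)f_i(z)$. Given this label, its terminal state has law $f_j\mu$, independently of the past. Let $\tau_1<\tau_2<\dots$ be the starting times of the marked blocks, with $\tau_k=\infty$ if there are fewer than $k$. Let $(I_k,J_k)$ be their labels. Then
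\[
\tau_{k+1}-\tau_k\ge1,\qquad |I_k-\tX(\tau_k)|\le n^2+3 .
\]

\emph{Step 2: the random walk.} Call $i$ \emph{safe} if $Q_j$ is good for all $|j-i|\le1$. For distinct safe $j$ and $i$, start the process from a terminal state with law $f_j\mu$. Let $q(j,i)$ be the probability that it reaches a marked block, that the first such block has first label $i$, and that the path stays in $B(j,L)\cap B(i,L)$ until this block starts.

Thus $q(j,i)$ is the integral of $c_*f_j(z')f_i(z)$ over the paths in $B(j,L)\cap B(i,L)$ that lead through unmarked blocks from a terminal state $z'$ to an initial state $z$. The measure on these paths is induced by $\mu$ and is invariant under time reversal. Hence
\[
q(j,i)=q(i,j).
\]
Set $q(j,i)=0$ for all other distinct pairs, and choose the diagonal so that $q$ is stochastic. The row $q(j,\cdot)$ depends only on $\omega\cap B(j,3L)$. So Lemma~\ref{lem:corrector} applies under the Poisson law, with $\omega_k=(\omega\cap Q_k)-k$ and $\Lambda=4L$. The function $\Phi(i)=i+\chi(i)$ satisfies
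\[
A\Phi=\Phi+t^{-1}\chi .
\]

Put $\hat I_{k+1}=I_{k+1}$ if the path after the $k$-th marked block is one of those counted in an off-diagonal entry $q(J_k,I_{k+1})$. Otherwise put $\hat I_{k+1}=J_k$. Let $\cH_k\supset\cF_0$ be generated by $\omega$, the path up to $\tau_k$, the earlier marks and $I_k$. If $\tau_k<\infty$ and $I_k$ is safe, then $\hat I_{k+1}$ has conditional law $A(I_k,\cdot)$ given $\cH_k$. Therefore
\[
S=\sum_{k\le t+1}\mathbf 1\{\tau_k\le t,\ I_k\text{ safe}\}\bigl(\Phi(\hat I_{k+1})-\Phi(I_k)-t^{-1}\chi(I_k)\bigr)
\]
satisfies $\EE[S\mid\cF_0]=0$. Moreover $|S|\le CLt^2$.

\emph{Step 3: the gaps between marks.} Let $\mathcal G$ be the event that the following two statements hold.
\begin{enumerate}
\item All cubes within distance $e^{3n}$ of the origin are good.
\item On every open subinterval of $[0,t]$ that contains no $\tau_k$, the path has diameter at most $8n^6$.
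\end{enumerate}
We claim that $\PP(\mathcal G^c)$ is negligible. The first statement is covered by Lemma~\ref{lem:good}, so fix an $\omega$ for which it holds.

A block that starts from $z$ before time $t$ is marked with probability $c_*\sum_if_i(z)\ge c\sum_i\alpha_i(z)$. The last sum is the probability that the block begins with an admissible path. Consider the blocks that start between an integer time $l$ and time $t$, in order, and let $N_k$ count those among the first $k$ that begin with an admissible path. Then
\[
(1+c)^{N_k}\,\mathbf 1\{\text{none of the first $k$ blocks is marked}\}
\]
is a supermartingale. So $N_k$ reaches $n^2$ before any mark with probability at most $(1+c)^{-n^2}$.

By stationarity, Proposition~\ref{prop:freq} applies from each integer time $l\le t$ and for each residue class. Take a union bound over these choices. Up to negligible probability, for every such $l$, the particle cannot leave $B(\tX(l),3n^6)$ during $[l,t]$ unless a marked block has started in between. This proves the claim.

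\emph{Step 4: conclusion.} Let $K$ be the number of $\tau_k\le t$. On $\mathcal G$, the labels $I_k,J_k$ with $k\le K$ are safe, and $\hat I_{k+1}=I_{k+1}$ for $k<K$. If $K\ge1$, the sum telescopes:
\[
S=\Phi(\hat I_{K+1})-\Phi(I_1)-t^{-1}\sum_{k\le K}\chi(I_k).
\]
Here $|I_1-\tX(0)|\le L$ and $|\hat I_{K+1}-\tX(t)|\le4L$. If $K=0$, then $S=0$ and $|\tX(t)-\tX(0)|\le L$. Put $\chi^*(x)=\max\{|\chi(i)|:|i-x|\le4L\}$. In both cases we have, on $\mathcal G$,
\[
|\tX(t)-\tX(0)-S|\le5L+\chi^*(\tX(0))+\chi^*(\tX(t))+t^{-1}\sum_{l=0}^{\lfloor t\rfloor}\chi^*(\tX(l)).
\]
By stationarity and Lemma~\ref{lem:corrector}, for every $u\ge0$,
\[
\|\chi^*(\tX(u))\|_2=\|\chi^*(\tX(0))\|_2\le L^Ct^{1/4}.
\]
Off $\mathcal G$ we use $|\tX(t)-\tX(0)-S|\le e^{Cn}$, which contributes $o(1)$ to the $L^2$ norm. Hence $\|\tX(t)-\tX(0)-S\|_2\le n^Ct^{1/4}$. Since $\EE[S\mid\cF_0]=0$, the proposition follows.
\end{proof}

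\begin{thebibliography}{99}

\bibitem{BBS} C.~Boldrighini, L.~A. Bunimovich and Ya.~G. Sinai. On the Boltzmann equation for the Lorentz gas. \emph{J. Statist. Phys.}, 32:477--501, 1983.

\bibitem{BT} S.~V. Bolotin and D.~V. Treschev. Hill's formula. \emph{Russian Math. Surveys}, 65:191--257, 2010.

\bibitem{BLM} S.~Boucheron, G.~Lugosi and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{BS} L.~A. Bunimovich and Ya.~G. Sinai. Statistical properties of Lorentz gas with periodic configuration of scatterers. \emph{Comm. Math. Phys.}, 78:479--497, 1980/81.

\bibitem{BFK} D.~Burago, S.~Ferleger and A.~Kononenko. Uniform estimates on the number of collisions in semi-dispersing billiards. \emph{Ann. of Math.}, 147:695--708, 1998.

\bibitem{EGH} D.~Elboim, A.~Gloria and F.~Hern\'andez. Diffusivity of the Lorentz mirror walk in high dimensions, 2025. arXiv:2505.01341.

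\bibitem{ES} D.~Elboim and A.~Sly. Infinite cycles in the interchange process in five dimensions, 2022. arXiv:2211.17023.

\bibitem{EK} S.~N. Ethier and T.~G. Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{Gal} G.~Gallavotti. Rigorous theory of the Boltzmann equation in the Lorentz gas. \emph{Nota interna} 358, Universit\`a di Roma, 1970.

\bibitem{GO} A.~Gloria and F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.}, 39:779--856, 2011.

\bibitem{Kif} Yu.~Kifer. \emph{Random Perturbations of Dynamical Systems}. Birkh\"auser, 1988.

\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem{LT} C.~Lutsko and B.~T\'oth. Invariance principle for the random Lorentz gas---beyond the Boltzmann--Grad limit. \emph{Comm. Math. Phys.}, 379:589--632, 2020.

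\bibitem{MW} K.~Matthies and R.~Winter. Improved geometric and recollision estimates for the invariance principle of the random Lorentz gas. \emph{Nonlinearity}, 39:035003, 2026. arXiv:2506.18539.

\bibitem{MaW} M.~Maxwell and M.~Woodroofe. Central limit theorems for additive functionals of Markov chains. \emph{Ann. Probab.}, 28:713--724, 2000.

\bibitem{Num} E.~Nummelin. A splitting technique for Harris recurrent Markov chains. \emph{Z. Wahrsch. Verw. Gebiete}, 43:309--318, 1978.

\bibitem{PU} M.~Peligrad and S.~Utev. A new maximal inequality and invariance principle for stationary sequences. \emph{Ann. Probab.}, 33:798--815, 2005.

\bibitem{Sin} Ya.~G. Sinai. Dynamical systems with elastic reflections. Ergodic properties of dispersing billiards. \emph{Uspehi Mat. Nauk}, 25(2):141--192, 1970.

\bibitem{Spo} H.~Spohn. The Lorentz process converges to a random flight process. \emph{Comm. Math. Phys.}, 60:277--290, 1978.

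\bibitem{Toth} B.~T\'oth. Semi-quenched invariance principle for the random Lorentz gas: beyond the Boltzmann--Grad limit. \emph{Entropy}, 27(4), 2025. arXiv:2501.00519.

\end{thebibliography}

\end{document}
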